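\documentclass[letterpaper,11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ent}{\mathrm{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\numBIS}{\ensuremath{\#\mathrm{BIS}}}
\newcommand{\numSAT}{\ensuremath{\#\mathrm{SAT}}}
\newcommand{\numCSPd}{\ensuremath{\#\mathrm{CSP}_d}}
\newcommand{\NP}{\ensuremath{\mathbf{NP}}}
\newcommand{\RP}{\ensuremath{\mathbf{RP}}}
\newcommand{\APred}{\leq_{\mathrm{AP}}}

\theoremstyle{plain}
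\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{A Dichotomy for Approximating Permissive \#CSP\\ at Every Degree Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study approximate counting for weighted constraint satisfaction
problems in which each variable occurs at most $d$ times. Constants are
available, and the weights of the variables come from a fixed compact set
with non-empty interior, which may be arbitrarily small. We prove a
dichotomy for every $d\geq 2$, every finite domain and every finite
permissive constraint language. Either a local Markov chain mixes in
polynomial time on all instances, and there is an FPRAS, or the problem is
at least as hard as approximately counting independent sets in bipartite
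graphs. For antiferromagnetic languages, the second case has no FPRAS
unless $\NP=\RP$. The permissive languages include all languages of
strictly positive functions, all monotone Boolean relations, and proper
colourings with more than $d$ colours. For all these problems, therefore,
slow mixing implies computational hardness.
\end{abstract}


\section{Introduction}
\label{sec:Intro}

An instance of a counting constraint satisfaction problem (\#CSP) consists
of variables over a finite domain and constraints, each of which gives a
non-negative weight to the values of a few variables. The task is to
compute the total weight of all assignments. Independent sets, matchings,
colourings and the partition functions of spin systems can all be counted
in this way. Exact counting is nearly always intractable, so one asks for
a fully polynomial randomized approximation scheme (FPRAS).

The answer often depends on the \emph{degree} of the instance, which is the
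greatest number of constraints in which a variable occurs. For example,
independent sets can be counted approximately in graphs of degree five
\cite{Weitz} but, unless $\NP=\RP$, not in graphs of degree six \cite{Sly}.
A classification for small degrees must account for all thresholds of this
kind, and few of them have been located.


\subsection{Bounded-degree counting CSP}

Without a degree bound, every Boolean \#CSP defined by relations is
solvable in polynomial time, equivalent to \numBIS{} or equivalent to
\numSAT{} \cite{DGJ}. Here \numBIS{} is the problem of counting independent
sets in bipartite graphs \cite{DGGJ}. It is the usual benchmark for
intermediate problems. No FPRAS is known for it, though Liu and Yin have
recently given a subexponential algorithm \cite{LY}. Weighted
classifications are known when all unary weights are available
\cite{BDGJM,CDGJLMR}.

Dyer, Goldberg, Jalsenius and Richerby \cite{DGJR} classified Boolean
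languages with constants for every degree bound $d\geq 6$. For
$3\leq d\leq 5$, they reduced the question to languages of monotone
relations, and they left $d=2$ open. Liu and Lu settled further monotone
cases \cite{LL}. Galanis, Goldberg and Yang removed the constants when the
degree bound is large enough in terms of the language \cite{GGY}. McQuillan
obtained hardness results for $d=2$ with weighted variables \cite{McQ}.
None of these results classifies weighted languages at a given small degree
bound.


\subsection{Mixing and hardness}

The standard algorithm for these problems is Glauber dynamics, which
repeatedly resamples one variable. For the hard-core model, Mossel, Weitz
and Wormald conjectured that approximation becomes hard at the point where
their lower bound for such chains begins \cite{MWW}. This is now known, and
more generally for antiferromagnetic two-spin systems, where the threshold
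is the uniqueness threshold of the regular tree \cite{Weitz,Sly,SS}. For
the hard-core model, Glauber dynamics mixes in polynomial time below the
threshold \cite{ALO} and at it \cite{CCYZ}.

Much less is known with more than two spins or with constraints of higher
arity. Galanis, \v{S}tefankovi\v{c} and Vigoda prove hardness for several
multi-spin systems by finding their phases on random regular graphs
\cite{GSV}, but matching algorithms are generally not known. Nor does slow
mixing always indicate hardness. The ferromagnetic Ising model mixes slowly
at low temperature, yet it has an FPRAS \cite{JS}.


\subsection{Our result}

We show that slow mixing does imply hardness, in great generality, once an
instance may use constants and may vary the weights of its variables
slightly. We consider \emph{permissive} languages, in which, roughly, a
partial assignment can always be completed by local choices. The definition
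is in Section~\ref{sec:Classes}.

Our main result, Theorem~\ref{thm:main}, applies to every finite permissive
language $\F$ over any finite domain, every degree bound $d\geq 2$, and
every compact set $\Lambda$ of positive weight vectors with non-empty
interior. Either heat-bath dynamics on balls of radius two mixes in
polynomial time on all instances, or the counting problem is \numBIS-hard.
If $\F$ is antiferromagnetic, the second case has no FPRAS unless
$\NP=\RP$. No parameter values are excluded, so the theorem also covers
systems that lie exactly on a threshold.

To our knowledge, this is the first approximation dichotomy that holds at
every degree bound for arbitrary domains and arities. It applies, in
weighted form, to the monotone languages left open in \cite{DGJR},
including at degree two. It also shows that the conjectured rapid mixing of
Glauber dynamics for $(d+2)$-colourings would follow, if $\NP\neq\RP$, from
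\emph{any} FPRAS for slightly weighted colourings with precoloured
vertices. The theorem does not say on which side a given language lies, and
it does not classify non-permissive languages or determine the complexity
of \numBIS.

The two cases are separated by one inequality. We attach pendant variables,
called probes, to an instance, and ask whether their squared covariances
with a function can add up to much more than its variance. If they cannot,
we reveal the variables gradually, in a way that leaves probes behind, and
the inequality bounds the rate at which variance is lost. If they can, we
glue together many copies of a single offending instance and obtain a
gadget with exactly two phases.

Several ingredients are adapted from earlier work. The inequality is a
variant of spectral independence \cite{ALO}. The revealing process is a
localization scheme in the sense of Chen and Eldan \cite{CE}, and it deletes
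constraints in the manner of the Edwards--Sokal coupling \cite{ES}. The idea
that a loss rate of order $1/t$ gives polynomial mixing is used in
\cite{CCYZ}. Controlling a second moment on random bipartite graphs by the
multiplicativity of a norm is due to \cite{GSV}, and the reduction from a
gadget with nearly independent terminals follows \cite{Sly,CGGGJSV}. The new
steps are the design of the revealing process and the construction of two
phases without any knowledge of the phase diagram.


\subsection{Organization}

Section~\ref{sec:Prelim} defines the problems and the Markov chain.
Section~\ref{sec:Classes} introduces permissive languages, probes and the
inequality, which we call stability. Section~\ref{sec:Mixing} proves that
stability implies rapid mixing. Section~\ref{sec:SimEq} shows that, when
stability fails, a noisy form of equality can be simulated at large arity.
The dichotomy and its consequences are in Section~\ref{sec:Complexity}.


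\section{Preliminaries}
\label{sec:Prelim}

\subsection{Basic notation}

The domain is $D=\{0,\dots,q-1\}$, with $q\geq 2$. We identify functions on
$D$ with vectors. Products, quotients, square roots and exponentials of
vectors are taken entrywise, and $\norm{\cdot}$ is the Euclidean norm. We
write $\ent$ for entropy. The letters $c$ and $C$ denote positive constants,
which may change from one use to the next. They depend only on the problem
being classified and on any gadgets that have been fixed.


\subsection{Weighted constraint satisfaction problems}

A \emph{language} $\F$ is a finite set of functions
$f\colon D^m\to\mathbb{Q}_{\geq 0}$, of various arities $m$. Relations are
identified with their indicator functions. Let
$\Lambda\subset(0,\infty)^q$ be compact with non-empty interior.

An \emph{instance} has a set $V$ of variables, a rational weight
$\lambda_v\in\Lambda$ for each $v\in V$, and a list of constraints. A
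constraint applies a member of $\F$ to a tuple of distinct variables and
constants from $D$. The weight of $x\in D^V$ is $\prod_v\lambda_v(x_v)$
times the product of the values of the constraints, and $Z(I)$ is the total
weight of all assignments to the instance $I$. The problem
$\numCSPd(\F,\Lambda)$ is:
\begin{description}
\setlength{\itemsep}{0pt}
\item[Input:] an instance $I$ in which each variable occurs in at most $d$
  constraints.
\item[Output:] $Z(I)$.
\end{description}
From now on, all instances have degree at most $d$, and $d\geq 2$.

If $Z(I)>0$, then $I$ is \emph{satisfiable}, and normalizing the weights
gives its \emph{Gibbs distribution} $\mu$. A partial assignment is
\emph{feasible} if it has positive probability. Conditioning on a feasible
partial assignment gives the Gibbs distribution of another instance,
obtained by \emph{pinning} those variables, that is, replacing them by
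constants.

Two variables are adjacent if they share a constraint. We write
$\partial u$ for the set of neighbours of $u$, and $\ball_i(u)$ for the ball
of radius $i$ about $u$.


\subsection{Markov chains}

One step of the \emph{block dynamics} chooses $u\in V$ uniformly and
resamples $\ball_2(u)$ from $\mu$, given the other variables. For
$\phi\colon D^V\to\R$, put
\[
  \Dir(\phi)=\sum_{u\in V}\E\Var\bigl(\phi\mid x_{V\setminus\ball_2(u)}\bigr).
\]
If $n=|V|$, the Dirichlet form of the chain is $\Dir/n$. The chain is an
average of projections, and each feasible assignment has probability at
least $e^{-Cn}$. Hence an inequality $\Var\phi\leq n^C\Dir(\phi)$ for all
$\phi$ implies mixing in polynomial time.

Suppose that, for every ball and every feasible assignment outside it, the
feasible assignments inside are connected by changes of one variable. Balls
have bounded size and weights are bounded, so $\Dir$ is then at most a
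constant times the corresponding sum over single variables. In that case
the same inequality gives polynomial mixing of Glauber dynamics.


\subsection{Approximation complexity}

An FPRAS takes an instance and $\epsilon>0$ and returns an estimate within a
factor $e^{\pm\epsilon}$, with probability at least $\frac34$, in time
polynomial in the input size and $1/\epsilon$. An \emph{AP-reduction} from
$f$ to $g$, written $f\APred g$, is an FPRAS for $f$ that may call, adaptively,
an oracle approximating $g$ to any inverse-polynomial accuracy \cite{DGGJ}.
We amplify success probabilities without comment. Since instances are closed
under pinning, a polynomial-time approximate sampler yields an FPRAS
\cite{JVV}.

We use two hardness results.

\begin{theorem}[\cite{CGGGJSV,Sly}]
\label{thm:known}
\numBIS{} is AP-reducible to counting independent sets in bipartite graphs
of maximum degree~$6$. Counting independent sets in arbitrary graphs of
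maximum degree~$6$ has no FPRAS unless $\NP=\RP$.
\end{theorem}


\section{Classes of languages}
\label{sec:Classes}

\subsection{Permissive languages}

We say that $\F$ is \emph{$d$-permissive} if one of the following holds.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(P1)] Whenever $g_1,\dots,g_d$ are each obtained from a member of $\F$
  by fixing all arguments but one, there is an $a\in D$ with
  $g_1(a)\cdots g_d(a)>0$.
\item[(P2)] $q=2$, and the support of each $f\in\F$ contains every tuple
  with exactly one 1 and is closed under changing 1s to 0s.
\end{itemize}
We may of course exchange 0 and 1 in (P2). Condition (P1) is a version of
the permissiveness of \cite{DSVW}. It holds for every language of strictly
positive functions, and for disequality when $q>d$. Condition (P2) holds for
every monotone Boolean relation without constant columns. For the rest of
the paper, $\F$ is $d$-permissive.

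Under (P1), we can \emph{repair} a set $X$ of variables by giving each in
turn a value that makes all its constraints positive. Afterwards, every
constraint that meets $X$ is positive. Under (P2), we repair $X$ by setting
it to zero. In both cases, repairing $V$ finds a feasible assignment if
there is one.

\begin{lemma}
\label{lem:patch}
Let $y$ be a feasible assignment to $\ball_1(u)$. Given any feasible
assignment outside $\ball_2(u)$, the conditional probability of $y$ is at
least $c$.
\end{lemma}
\begin{proof}
Combine the two assignments and repair $X=\ball_2(u)\setminus\ball_1(u)$.
No constraint meets both $\ball_1(u)$ and $V\setminus\ball_2(u)$. Under (P1),
the constraints that avoid $X$ are therefore positive as well. Under (P2),
each constraint sees a tuple lying below one in its support. So $y$ has a
feasible extension. The ball has boundedly many assignments, and their
non-zero conditional weights have bounded ratios.
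\end{proof}


\subsection{Probes and stability}

Fix a rational $\lambda_0$ in the interior of $\Lambda$. Take $f\in\F$ of
arity $m\geq 2$, and one of its positions, which we write first. We can join
variables $v$ and $v'$ by the two constraints $f(v,\bar y)$ and
$f(v',\bar y)$, where $\bar y$ consists of $m-1$ new variables of weight
$\lambda_0$. This uses one occurrence of each of $v$ and $v'$. Summing over
$\bar y$ gives the \emph{connector}
\[
  J(a,a')=\sum_{\bar y}f(a,\bar y)f(a',\bar y)\prod_j\lambda_0(y_j).
\]
There are finitely many connectors. Each is a Gram matrix, and its entries
are strictly positive because $\F$ is permissive and $d\geq 2$. By the
Perron--Frobenius theorem, we can fix a positive vector $\zeta_J$ and
$\gamma_J>0$ with $J(\lambda_0\zeta_J)=\gamma_J\zeta_J$. Then
\[
  P_J(a,w)=\frac{J(a,w)\lambda_0(w)\zeta_J(w)}{\gamma_J\zeta_J(a)}
\]
is a positive stochastic matrix.

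Call $a,a'\in D$ \emph{twins} if $P_J(a,\cdot)=P_J(a',\cdot)$ for every
connector $J$. Two rows of a Gram matrix are proportional only if the
underlying vectors are. So, for twins, $f(a,\cdot)$ and $f(a',\cdot)$ are
proportional for every $f$ of arity at least two and every position.

A \emph{probed instance} is formed from a satisfiable instance by choosing
distinct \emph{hosts} of degree at most $d-1$ and joining each host, by some
connector $J$, to a new variable called its \emph{probe}. The probe has the
weight $\lambda_0\zeta_J$, which need not lie in $\Lambda$. Summing out the
probe multiplies the weight of its host $v$ by $\gamma_J\zeta_J$. Given the
original variables, the probe has distribution $P_J(x_v,\cdot)$.

For a function $\psi$ of the original variables and a probe $e$, define
$b_e\in\R^q$ by
\[
  b_e(w)=\Cov\bigl(\psi,\ind[x_e=w]\bigr).
\]
We say that the problem $\numCSPd(\F,\Lambda)$ is \emph{$K$-stable} if
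\begin{equation}
\label{eq:stable}
  \sum_e\norm{b_e}^2\leq K\Var\psi
\end{equation}
for every probed instance and every such $\psi$.


\section{Rapid mixing}
\label{sec:Mixing}

In this section the problem is $K$-stable, and constants may depend on $K$.
Fix a satisfiable instance with $n\geq 2$ variables. Let $S$ be a set of
variables at pairwise distance at least six, and let
$O=V\setminus\bigcup_{u\in S}\ball_2(u)$. No constraint meets two of these
balls, so they are independent given $x_O$. Let $\psi$ be a function of
$x_O$. We will show that pinning $S$ reduces the variance of $\psi$ by at
most a polynomial factor.

For $u\in S$, let $W_u(x_{\partial u})$ be the sum, over the values of $u$,
of its weight times the product of its constraints. The non-zero values of
$W_u$ lie in $[c,C]$. Fix a rational grid $\Lambda_1\subset\Lambda$ with
three values in each coordinate, so that a polynomial of degree at most two
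is determined by its values on $\Lambda_1$.

A \emph{query} at $u$ is a tuple $Q=(v,Y,y,\lambda,J)$ in which
$v\in\partial u$, $Y\subseteq\partial u\setminus\{v\}$, $y\in D^Y$,
$\lambda\in\Lambda_1$ and $J$ is a connector. We require that $W_u$ be
positive on every extension of $y$. Put
\[
  R_Q(x)=\ind[x_Y=y]\,
  \frac{\lambda(x_v)\zeta_J(x_v)}{\lambda_v(x_v)\,W_u(x_{\partial u})}.
\]
There are boundedly many queries at $u$, so we can fix a constant $\alpha>0$
with $\alpha\sum_QR_Q\leq\frac12$. Given $x\sim\mu$, the \emph{report} at
$u$ is $Q$ with probability $\alpha R_Q(x)$, and is the tuple
$x_{\partial u}$ with the remaining probability. Reports at different
variables are independent given $x$. Every non-zero conditional probability
of a report is at least~$c$.

We will consider \emph{data} in which each $u\in S$ is \emph{hidden}
(we learn nothing), \emph{reported} (we learn its report) or \emph{revealed}
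(we learn $x_{\partial u}$).

\begin{lemma}
\label{lem:posterior}
Given any data, the distribution of $x_{V\setminus S}$ is a marginal of a
probed instance. This has one probe for each report that is a query.
\end{lemma}
\begin{proof}
In the marginal of $\mu$ on $V\setminus S$, each $u\in S$ contributes the
factor $W_u$. Learning $x_{\partial u}$ pins $\partial u$. Learning the query
$Q$ multiplies the weight by $R_Q$, which cancels $W_u$. This has the same
effect as deleting $u$ and its constraints, pinning $Y$ to $y$, changing the
weight of $v$ to $\lambda$ and attaching a probe to $v$ by $J$. The variable
$v$ has lost at least one constraint, so it can be a host.
\end{proof}

The next lemma says that the probe left at $u$ detects a constant fraction
of what $x_{\partial u}$ reveals about $\psi$.

\begin{lemma}
\label{lem:detect}
Let $\mu'$ be $\mu$ conditioned on any data at $S\setminus\{u\}$, and put
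$I_u=\Var_{\mu'}\E_{\mu'}[\psi\mid x_{\partial u}]$. Let $b_Q$ be the
covariance vector of the new probe when we also learn the query $Q$ at $u$.
Then
\[
  \sum_Q\mu'(\text{the report at $u$ is }Q)\,\norm{b_Q}^2\geq c\,I_u.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:patch}, every feasible value of $x_{\partial u}$ has
$\mu'$-probability at least $c$. So does every query that can be reported.

Suppose that $(v,Y,y)$ begins such a query. Condition $\mu'$ on $x_Y=y$ and
reweight it by $1/W_u$. In the resulting distribution, let $m(a)$ be the
probability that $x_v=a$. If $m(a)>0$, then $m(a)\geq c$, and we let
$\beta(a)$ be the mean of $\psi$ given $x_v=a$. Let $\Delta$ be the maximum
of $|\beta(a)-\beta(a')|$ over all these choices.

We first show that $I_u\leq C\Delta^2$. Put
$g=\E_{\mu'}[\psi\mid x_{\partial u}]$, and note that reweighting by a
function of $x_{\partial u}$ does not change $g$. Under (P1), $W_u$ is
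positive everywhere, so every triple $(v,Y,y)$ is allowed. Reweight $\mu'$ by
$1/W_u$ and expose the variables of $\partial u$ one at a time. The
conditional mean of $\psi$ changes by at most $\Delta$ at each step, and ends
at $g$. Under (P2), changing a 1 to a 0 at $v$ in a feasible value of
$x_{\partial u}$ gives another feasible value. Taking
$Y=\partial u\setminus\{v\}$ shows that this changes $g$ by at most $\Delta$.
In both cases, $g$ is always within $|\partial u|\Delta$ of a fixed number,
which proves the claim.

Now suppose that $\Delta>0$ is attained at $(v,Y,y)$ and values $a,a'$. These
are not twins. Otherwise the conditional distribution of the other variables
would be the same for $x_v=a$ and $x_v=a'$, and $\psi$ does not depend on
$x_v$. Choose $J$ with $P_J(a,\cdot)\neq P_J(a',\cdot)$. Given the query
$Q=(v,Y,y,\lambda,J)$, the distribution of $x_v$ is proportional to
$\omega=m\lambda\zeta_J/\lambda_v$, and the conditional mean of $\psi$ is
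still $\beta$. Therefore
\[
  \Bigl(\sum_i\omega(i)\Bigr)^2b_Q=\sum_{i<j}\omega(i)\omega(j)
  \bigl(\beta(i)-\beta(j)\bigr)\bigl(P_J(i,\cdot)-P_J(j,\cdot)\bigr),
\]
where the sums are over the support of $m$. The right-hand side is a
quadratic polynomial in $\lambda$, and its coefficient of
$\lambda(a)\lambda(a')$ has norm at least $c\Delta$. So its value has norm at
least $c\Delta$ for some $\lambda\in\Lambda_1$. As $\sum_i\omega(i)\leq C$,
the corresponding query has $\norm{b_Q}\geq c\Delta$.
\end{proof}

\begin{lemma}
\label{lem:conserve}
$\Var\psi\leq n^C\,\E\Var(\psi\mid x_S)$.
\end{lemma}
\begin{proof}
For $t\in[0,1]$, let each $u\in S$ independently be hidden, reported or
revealed, with respective probabilities $(1-t)^2$, $2t(1-t)$ and $t^2$. Let
$F(t)=\E\Var(\psi\mid\text{data})$. Let $F_{u,0}\geq F_{u,1}\geq F_{u,2}$ be
the same expectation when $u$ is forced to be hidden, reported or revealed.
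The law of total variance gives $F_{u,0}-F_{u,2}=\E I_u$, so
\[
  -F'(t)=\sum_{u\in S}\bigl[2(1-t)(F_{u,0}-F_{u,1})
          +2t(F_{u,1}-F_{u,2})\bigr]\leq 2\sum_{u\in S}\E I_u.
\]
By Lemma~\ref{lem:posterior}, we may apply \eqref{eq:stable} after
conditioning on the data. Taking expectations and using
Lemma~\ref{lem:detect}, we get
\[
  KF(t)\geq 2t(1-t)\,c\sum_{u\in S}\E I_u.
\]
Thus $-F'(t)\leq CF(t)/(t(1-t))$. With $\delta=1/(2n)$, integration gives
$F(\delta)\leq n^CF(1-\delta)$.

It remains to treat the two ends. At time $\delta$, all of $S$ is hidden
with probability at least $\frac14$, so $F(\delta)\geq\frac14\Var\psi$.

Next, fix data in which exactly $j$ members of $S$ are not revealed. Consider
any feasible values for their neighbourhoods that are consistent with the
data. By Lemma~\ref{lem:patch}, these values have probability at least $c^j$
given the data and \emph{any} feasible $x_O$. Learning them therefore
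multiplies each probability of $x_O$, and hence the variance of $\psi$, by at
least $c^j$. At time $1-\delta$, each $u$ fails to be revealed with
probability at most $2\delta$, independently of $x$. Hence
\[
  F(1-\delta)\leq(1+2\delta/c)^nF(1)\leq CF(1).
\]
Finally, $x_S$ is independent of $x_O$ once the neighbours of $S$ are known,
so $F(1)\leq\E\Var(\psi\mid x_S)$.
\end{proof}

\begin{proposition}
\label{prop:mix}
If the problem is $K$-stable for some $K$, then $\Var\phi\leq n^C\Dir(\phi)$
for every satisfiable instance and every $\phi$.
\end{proposition}
\begin{proof}
Let $S$ be as above and put $\psi=\E[\phi\mid x_O]$. The balls are
independent given $x_O$, so the Efron--Stein inequality gives
$\E(\phi-\psi)^2\leq\Dir(\phi)$. Hence $\Var\phi\leq\Var\psi+\Dir(\phi)$ and
\[
  \E\Var(\psi\mid x_S)\leq 2\,\E\Var(\phi\mid x_S)+2\,\Dir(\phi).
\]
By Lemma~\ref{lem:conserve},
\begin{equation}
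\label{eq:step}
  \Var\phi\leq n^C\bigl(\E\Var(\phi\mid x_S)+\Dir(\phi)\bigr).
\end{equation}
Partition $V$ greedily into boundedly many sets $S_1,\dots,S_\chi$, each with
pairwise distances at least six. Apply \eqref{eq:step} to $S_1$, then to
$S_2$ in the instance with $S_1$ pinned, and so on. Pinning cannot decrease
distances or enlarge balls. So each $S_i$ remains admissible, and the average
of $\Dir(\phi)$ over the pinned instances is at most its original value.
After $\chi$ steps, no variance remains.
\end{proof}


\section{Simulating equality}
\label{sec:SimEq}

We now show that a single violation of \eqref{eq:stable}, with a large enough
constant, allows us to simulate functions of the form
$A^{\otimes r}+\theta B^{\otimes r}$. Such a function behaves like one
Boolean variable of degree $r$, seen through a noisy channel. It plays the
part that equality plays in \cite{DGJR}.


\subsection{Gadgets and lifts}

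A \emph{gadget} is an instance with $k$ distinguished \emph{ports}, which are
variables of degree one that carry no weight. Its \emph{signature} is the
tensor $T$ on $D^k$ in which $T(\xi)$ is $\prod_e\sqrt{\lambda_0(\xi_e)}$
times the total weight of the assignments that give the ports the values
$\xi$. We \emph{glue} ports of two different gadgets by identifying them and
giving the resulting variable, of degree two, the weight $\lambda_0$. This
contracts the signatures. We may also multiply that weight by any vector
close enough to the all-ones vector, which we call a \emph{field}. Until
Lemma~\ref{lem:two}, we allow irrational weights in the interior of
$\Lambda$.

Let $T$ be a strictly positive tensor on $D^k$. For vectors
$z=(z_1,\dots,z_k)$, put $T(z)=\sum_\xi T(\xi)\prod_ez_e(\xi_e)$. Let
$\norm{T}$ be the maximum of $T(z)$ over non-negative unit vectors, and let
$\M(T)$ be the set of maximizers. If $z\in\M(T)$, then
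\begin{equation}
\label{eq:stationary}
  z_e=T(z_1,\dots,z_{e-1},\,\cdot\,,z_{e+1},\dots,z_k)/\norm{T}
  \qquad\text{for every }e.
\end{equation}
Thus each $z_e$ is strictly positive and is determined by the other vectors.

Define $\pi_z(\xi)=T(\xi)\prod_ez_e(\xi_e)/T(z)$. For a distribution $\pi$ on
$D^k$ with marginals $p=(p_1,\dots,p_k)$, put
\[
  \Phi_T(\pi)=\ent(\pi)+\sum_\xi\pi(\xi)\log T(\xi)-\frac12\sum_e\ent(p_e).
\]
We regard $T\otimes T$ as a tensor with $k$ ports over the domain $D^2$. The
multiplicativity in part (ii) below is well known \cite{ZCH}, but we also
need the cases of equality.

\begin{lemma}
\label{lem:norm}
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] The maximum of $\Phi_T$ is $\log\norm{T}$. It is attained exactly
  at the $\pi_z$ with $z\in\M(T)$, and these have marginals $z_e^2$.
\item[(ii)] $\norm{T\otimes T}=\norm{T}^2$, and the maximizers of
  $\Phi_{T\otimes T}$ are the $\pi_z\otimes\pi_{z'}$ with $z,z'\in\M(T)$.
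\item[(iii)] The set $\{(z_1^2,\dots,z_k^2)\mid z\in\M(T)\}$ contains no
  line segment.
\end{itemize}
\end{lemma}
\begin{proof}
$\Phi_T(\pi)$ equals $\log T(\sqrt p)$ minus the relative entropy of $\pi$
with respect to $\pi_{\sqrt p}$. Together with \eqref{eq:stationary}, this
gives (i).

For (ii), let $X_1,\dots,X_k$ be non-negative matrices of unit Frobenius
norm, and put $z_e(a)=\norm{X_e(a,\cdot)}$. Then
\[
  (T\otimes T)(X)=\sum_\xi T(\xi)\,
  T\bigl(X_1(\xi_1,\cdot),\dots,X_k(\xi_k,\cdot)\bigr)
  \leq\norm{T}\,T(z)\leq\norm{T}^2.
\]
Equality requires that $z\in\M(T)$ and that, for every $\xi$, the normalized
rows $X_e(\xi_e,\cdot)/z_e(\xi_e)$ form a maximizer. Each vector of a
maximizer is determined by the others, so the normalized row does not depend
on $\xi_e$. Hence $X_e=z_e\otimes z'_e$ with $z'\in\M(T)$. Every such $X$
attains equality, and we can apply (i).

For (iii), $T(\sqrt p)$ is analytic on the product of the open simplices. If
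it equals $\norm{T}$ on a segment, then it does so along the whole line, up
to the boundary. This gives a maximizer with a zero entry, which is
impossible.
\end{proof}

An \emph{$N$-lift} of $T$ has $N$ left copies and $N$ right copies of $T$.
For each $e$, a permutation $\sigma_e$ specifies that port $e$ of the $i$th
left copy is glued to port $e$ of the $\sigma_e(i)$th right copy. A
\emph{configuration} is a list $\xi_1,\dots,\xi_N\in D^k$ of values for the
left copies, and its weight is the product of the $2N$ tensor entries. Its
\emph{type} $\hat\pi$ is the empirical distribution of the $\xi_i$, and we
write $\hat p_e$ for the marginals of $\hat\pi$. A pair of configurations,
with types $\hat\pi$ and $\hat\pi'$, has a \emph{joint type} $\hat\rho$,
which is the empirical distribution of the pairs $(\xi_i,\xi'_i)$.

\begin{lemma}
\label{lem:lift}
Let $T$ lie in a fixed compact set of positive tensors, let one or two points
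$z\in\M(T)$ be given, and let $N$ be large. With probability at least
$1-\exp(-N^{1/4})$, a uniformly random $N$-lift has these properties.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(a)] For each $\rho$, the pairs of configurations of joint type $\rho$
  have total weight at most
  $\norm{T}^{2N}\exp(N\Phi_{T\otimes T}(\rho)+N^{2/3})$.
\item[(b)] For each given $z$, the configurations of type within $C/N$ of
  $\pi_z$ have total weight at least $\norm{T}^{2N}\exp(-N^{2/3})$.
\item[(c)] Suppose that the weight of each configuration is changed by a
  factor within $e^{\pm\Gamma}$, where $\Gamma\geq N^{2/3}$. Then, except
  with probability $e^{-\Gamma}$, two independent samples satisfy
  $\Phi_{T\otimes T}(\hat\rho)\geq 2\log\norm{T}-10\Gamma/N$.
\end{itemize}
\end{lemma}
\begin{proof}
Give values to the left and right copies, with empirical distributions $\pi$
and $\pi'$ that have the same marginals $p$. The permutation $\sigma_e$ is
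consistent with these values with probability $1/\binom{N}{Np_e}$, a
reciprocal multinomial coefficient. By Stirling's formula, the expected total
weight for $(\pi,\pi')$ is $\exp(N\Phi_T(\pi)+N\Phi_T(\pi'))$, up to a factor
$N^{\pm C}$. A pair of configurations is a configuration of the same lift of
$T\otimes T$, and there are polynomially many types. So (a) follows from
Lemma~\ref{lem:norm} and Markov's inequality.

For (b), round $\pi_z$ to a type, and let $Y$ be the total weight of the
configurations of that type. The same formula gives
$\E Y\geq N^{-C}\norm{T}^{2N}$ and $\E Y^2\leq N^C\norm{T}^{4N}$. By the
Paley--Zygmund inequality, $Y\geq\E Y/2$ with probability at least $N^{-C}$.
Composing one $\sigma_e$ with a transposition affects two right copies, so it
changes $\log Y$ by at most $C$. The bounded-differences inequality for
permutations \cite{McD} gives
$\Pr(|\log Y-\E\log Y|>s)\leq 2\exp(-cs^2/N)$. Hence
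$\E\log Y\geq 2N\log\norm{T}-C\sqrt{N\log N}$, and (b) fails with probability
at most $\exp(-cN^{1/3})$.

Given (a) and (b), the exceptional event in (c) has probability at most
$N^C\exp(-10\Gamma+4\Gamma+3N^{2/3})\leq e^{-\Gamma}$.
\end{proof}

The next lemma is the familiar passage from two-replica concentration to
approximate independence (see, for example, \cite{BC}).

\begin{lemma}
\label{lem:sample}
Let $\mu$ be any distribution on configurations, let $y_1,\dots,y_r\in D^k$,
and choose $i_1,\dots,i_r$ independently and uniformly from $\{1,\dots,N\}$.
The random variable $\mu(\xi_{i_1}=y_1,\dots,\xi_{i_r}=y_r)$ has mean
$\E\prod_j\hat\pi(y_j)$ and variance at most
$r\,\E\norm{\hat\rho-\hat\pi\otimes\hat\pi'}_\infty$. The expectations here
are over independent samples from $\mu$.
\end{lemma}
\begin{proof}
The mean is clear. The second moment is $\E\prod_j\hat\rho(y_j,y_j)$ and the
squared mean is $\E\prod_j\hat\pi(y_j)\hat\pi'(y_j)$. All the factors lie in
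$[0,1]$, so we can compare the products one factor at a time.
\end{proof}

We turn a lift into a gadget by \emph{opening} distinct left copies
$i_1,\dots,i_r$ at a port $e_0$. To do so, delete these copies, keep the $r$
freed ports numbered $e_0$, and pin the other freed ports to 0. Let $y_j$ be
the tuple with $w_j$ in position $e_0$ and 0 elsewhere. If $\mu$ is the Gibbs
distribution before the deletion, the new signature at $(w_1,\dots,w_r)$ is
proportional to
\begin{equation}
\label{eq:open}
  \frac{\mu(\xi_{i_1}=y_1,\dots,\xi_{i_r}=y_r)}{T(y_1)\cdots T(y_r)}.
\end{equation}


\subsection{Unstable gadgets}

Fix $\eta>0$ so that $\lambda_0e^h$ is in the interior of $\Lambda$ whenever
$\norm{h}_\infty\leq\eta$. A path of $\ell$ copies of a connector $J$, with
weight $\lambda_0$ on its inner variables, has matrix
$J_\ell=J(\operatorname{diag}(\lambda_0)J)^{\ell-1}$. Put
\[
  L_J(a,w)=J_\ell(a,w)\sqrt{\lambda_0(w)}/\zeta_J(a).
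\]
Then $L_J(a,w)/L_J(0,w)=P_J^\ell(a,w)/P_J^\ell(0,w)$, which tends to~1 as
$\ell\to\infty$. Fix $\ell$ so that all these ratios lie within
$e^{\pm\eta}$, for every connector.

Take a probed instance with Gibbs distribution $\nu$ and probes
$e=1,\dots,k$, and let $h=(h_1,\dots,h_k)\in[-\eta,\eta]^{kq}$. Give probe
$e$ the weight $\lambda_0e^{h_e}$, and join it to a new port by a path of
$\ell$ copies of its own connector. Write $L_e$ for the corresponding matrix.
The result is a gadget whose signature $T_h$ is strictly positive and
satisfies
\[
  T_h(z)\propto\E_\nu\prod_e e^{h_e(x_e)}(L_ez_e)(x_e).
\]
For non-negative unit vectors $z$, define $G(z)\in[-\eta,\eta]^{kq}$ by
\[
  G(z)_e(a)=\log\frac{(L_ez_e)(a)}{(L_ez_e)(0)}.
\]
When $h=-G(z)$, the factors in the product are constant, so the distribution
$\nu$ is left undisturbed.

\begin{lemma}
\label{lem:unstable}
There is a constant $K_0$, independent of the probed instance, with the
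following property. If $z\in\M(T_h)$ and $h=-G(z)$, then the probed instance
satisfies \eqref{eq:stable} with $K=K_0$, for every $\psi$.
\end{lemma}
\begin{proof}
Put $u_e=L_e^{\mathsf T}(b_e/L_ez_e)$ and $g_e=(L_eu_e)/(L_ez_e)$, and regard
$g_e$ as a function of $x_e$. Then
\[
  \ip{u_e,z_e}=\sum_ab_e(a)=0,\qquad
  \Cov(\psi,g_e)=\norm{u_e}^2,\qquad |g_e|\leq C\norm{u_e}.
\]
Since $z$ is a maximizer, every small real $s$ satisfies
\[
  \E_\nu\prod_e(1+sg_e)=\frac{T_h(z+su)}{T_h(z)}
  \leq\prod_e\bigl(1+s^2\norm{u_e}^2\bigr)^{1/2}.
\]
The linear term on the left must vanish, and the quadratic terms give
$\sum_{e\neq e'}\E g_eg_{e'}\leq\sum_e\norm{u_e}^2$. Hence
$\Var(\sum_eg_e)\leq C\sum_e\norm{u_e}^2$. By the Cauchy--Schwarz inequality,
\[
  \Bigl(\sum_e\norm{u_e}^2\Bigr)^2=\Cov\Bigl(\psi,\sum_eg_e\Bigr)^2
  \leq C\Var\psi\sum_e\norm{u_e}^2.
\]

It remains to show that $\norm{u_e}\geq c\norm{b_e}$. Let $J$ be the
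connector of $e$. The probe depends on the original variables only through
$P_J$, so $b_e=\lambda_0\zeta_J\cdot Jy$ for some vector $y$. Thus
\[
  u_e=\sqrt{\lambda_0}\cdot J_\ell\bigl((\lambda_0/L_ez_e)\cdot Jy\bigr).
\]
The matrices $J_\ell$ and $J$ have the same kernel, because $J$ is symmetric
and $\lambda_0$ is positive. So $u_e=0$ implies that
$\ip{Jy,(\lambda_0/L_ez_e)\cdot Jy}=0$, and hence that $b_e=0$. The map
$b_e\mapsto u_e$ is therefore injective on a subspace that depends only on
$J$. It varies continuously with $z_e$, which lies in a compact set, and this
gives the uniform bound.
\end{proof}

For the rest of this section, \emph{assume that the problem is not
$K_0$-stable}, and fix a probed instance that shows this.


\subsection{Selecting two phases}

Lifts of $T_h$ will have more than one phase for a suitable $h$, but they may
have infinitely many. The following lemma allows us to discard all but two.
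Let $\Q$ be the set of functions on $\R^m$ of the form
$\sum_j(\alpha_jp_j-\beta_jp_j^2)$, with $\alpha_j\in\R$ and $\beta_j\geq 0$.

\begin{lemma}
\label{lem:select}
Let $\vartheta$ be a probability measure on $\R^m$ whose support $X$ is
compact, has at least two points and contains no line segment. There are
distinct $p^0,p^1\in X$ such that, for every $t\in(0,1)$, the measure
$(1-t)\delta_{p^0}+t\delta_{p^1}$ is a weak limit of probability measures
proportional to $e^Q\vartheta$, with $Q\in\Q$.
\end{lemma}
\begin{proof}
We first find sets $X=X_0\supseteq X_1\supseteq\dots\supseteq
X_j=\{p^0,p^1\}$ such that each $X_i$ is the set of maximizers on $X_{i-1}$
of some $Q_i\in\Q$.

If a coordinate is neither constant nor injective on the current set,
restrict to one of its level sets that has at least two points. This is done
by maximizing a negated square. Each such step makes another coordinate
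constant, so we reach a set on which some coordinate $s$ is injective.

Suppose that the values of $s$ form an interval. The set is then a continuous
curve parameterized by $s$. It is not a segment, so some coordinate or its
negative is a non-concave function $\varphi(s)$. Choose a point $s_0$ at
which $\varphi$ lies below its least concave majorant, and maximize $\varphi$
minus a supporting line of the majorant at $s_0$. There are maximizers on
both sides of $s_0$, and none at $s_0$. So we may assume that the values of
$s$ have a gap. Maximizing minus the squared distance of $s$ from the
midpoint of this gap leaves two points, with $s(p^0)<s(p^1)$.

Let $U_0$ and $U_1$ be small disjoint open neighbourhoods of $p^0$ and $p^1$.
Say that $Q$ \emph{works} on $X_i$ if the maximizers of $Q+\tau s$ on $X_i$
lie in $U_0\cup U_1$ for all $\tau\in[-1,1]$, lie in $U_0$ for $\tau=-1$, and
lie in $U_1$ for $\tau=1$. The zero function works on $X_j$. If $Q$ works on
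$X_i$, then $Q+RQ_i$ works on $X_{i-1}$ for all large $R$. Indeed, as
$R\to\infty$ and $\tau\to\tau'$, any limit of maximizers lies in $X_i$ and
maximizes $Q+\tau's$ there. So some $Q\in\Q$ works on $X$.

Every open set that meets $X$ has positive measure. Hence, as $R\to\infty$,
the probability measure proportional to $e^{R(Q+\tau s)}\vartheta$
concentrates on $U_0\cup U_1$, uniformly in $\tau$ by compactness. The mass
of $U_1$ tends to 0 for $\tau=-1$ and to 1 for $\tau=1$. It is continuous in
$\tau$, so it equals $t$ for some $\tau$. Now shrink $U_0$ and $U_1$.
\end{proof}

\begin{lemma}
\label{lem:limit}
There are distinct positive unit vectors $A,B\in\R^q$ such that, for every
$r$, the tensor $A^{\otimes r}+B^{\otimes r}$ is a limit of scalar multiples
of signatures of gadgets.
\end{lemma}
\begin{proof}
For each large $N$, take a grid of spacing $O(N^{-1/3})$ in
$[-\eta,\eta]^{kq}$. It has polynomially many points, so there are
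permutations that satisfy Lemma~\ref{lem:lift} for $T_h$ at every grid point
$h$. For arbitrary $h$, let $\mu_h$ be the Gibbs distribution of the lift of
$T_h$ by these permutations. Its weights are within a factor
$\exp(\pm CN^{2/3})$ of those at a nearest grid point.

The map $h\mapsto-\E_{\mu_h}G(\sqrt{\hat p})$ is continuous and takes the
cube to itself. By Brouwer's theorem, it has a fixed point $h_N$. Pass to a
subsequence on which $h_N\to h$ and the distribution of $\hat p$ under
$\mu_{h_N}$ converges weakly to some $\vartheta$. By
Lemma~\ref{lem:lift}(c), Lemma~\ref{lem:norm} and continuity, the distance
from $\hat\rho$ to the set $\{\pi_z\otimes\pi_{z'}\mid z,z'\in\M(T_h)\}$
tends to zero in probability. So $\sqrt p\in\M(T_h)$ for every $p$ in the
support of $\vartheta$, and
\[
  h=-\int G(\sqrt p)\,d\vartheta(p).
\]
If $\vartheta$ were a point mass, Lemma~\ref{lem:unstable} would contradict
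the choice of the probed instance. By Lemma~\ref{lem:norm}(iii),
Lemma~\ref{lem:select} applies to $\vartheta$. Let $p^0$ and $p^1$ be the
points that it provides, and choose $e_0$ with $p^0_{e_0}\neq p^1_{e_0}$.

Choose a fixed number of left copies at random. Open $r$ of them at $e_0$,
and place a field on one port of each of the others. By
Lemma~\ref{lem:sample}, as $N\to\infty$ these copies behave like independent
samples from $\pi_{\sqrt p}$, where $p\sim\vartheta$. A field on port $e$
that multiplies the weight of the value $w$ by $1+\epsilon$ therefore
contributes the factor $1+\epsilon p_e(w)$. By \eqref{eq:open}, the tensor
\begin{equation}
\label{eq:mixture}
  \int\Psi(p)\prod_{e\neq e_0}p_e(0)^{r/2}\;
  \bigl(\sqrt{p_{e_0}}\bigr)^{\otimes r}\,d\vartheta(p)
\end{equation}
is a limit of multiples of signatures whenever $\Psi$ is a finite product of
such factors, with small $|\epsilon|$.

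As $M\to\infty$, we have, uniformly for $s\in[0,1]$,
\[
  (1+\alpha s/M)^M\to e^{\alpha s},\qquad
  \bigl(1+s\sqrt{\beta/M}\bigr)^M\bigl(1-s\sqrt{\beta/M}\bigr)^M
  \to e^{-\beta s^2}.
\]
So we may also take $\Psi=e^Q$ for any $Q\in\Q$. By Lemma~\ref{lem:select},
we may then replace $\Psi\vartheta$ in \eqref{eq:mixture} by
$(1-t)\delta_{p^0}+t\delta_{p^1}$. Choose $t$ to make the two coefficients
equal, and put $A=\sqrt{p^0_{e_0}}$ and $B=\sqrt{p^1_{e_0}}$.
\end{proof}


\subsection{Polynomial accuracy}

Lemma~\ref{lem:limit} gives no bound on the size of its gadgets. We therefore
use it once, to fix a gadget, and then take lifts again. Choose $w\in D$ with
$A(w)<B(w)$. For a tensor $T$ and $s>0$, let $T^{(s)}$ be obtained by
multiplying by $s$ the entries with $\xi_1=w$. For $s$ near 1, a lift of
$T^{(s)}$ is a lift of $T$ with a field on every port numbered~1.

\begin{lemma}
\label{lem:two}
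There are a gadget with rational weights and positive signature $T$, with
$k\geq 2$ ports, and an algebraic number $s_*$, such that
$\M(T^{(s_*)})=\{z^0,z^1\}$, where $z^0_1(w)<z^1_1(w)$ and
$z^0_k\neq z^1_k$. The fields corresponding to all $s$ near $s_*$ are
available.
\end{lemma}
\begin{proof}
Let $\kappa=\ip{A,B}<1$ and fix $\kappa'\in(\kappa,1)$. Choose closed balls
$U_A$ and $U_B$ of positive vectors about $A$ and $B$, so small that they are
separated by the $w$th coordinate, that $\ip{B,z}/\ip{A,z}\leq\kappa'$ on
$U_A$, and that the symmetric inequality holds on $U_B$. Let $s$ range over a
rational interval $[1-\epsilon,1+\epsilon]$. We take $\epsilon$ so small that
the fields are available and the normalizations of $A^{(s)}$ and $B^{(s)}$
are in the interiors of $U_A$ and $U_B$.

First consider $T=A^{\otimes k}+B^{\otimes k}$, for large $k$. Every
non-negative unit vector $z$ has $\ip{A,z}\ip{B,z}\leq(1+\kappa)/2$. So the
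product of the two terms of $T^{(s)}(z)$ is exponentially small in $k$. At a
maximizer, one term is therefore exponentially small and the other is at
least $\max(\norm{A^{(s)}},\norm{B^{(s)}})-o(1)$. By \eqref{eq:stationary},
every maximizer is in the interior of $U_A^k$ or of $U_B^k$. As $A(w)<B(w)$,
only the first is possible for $s=1-\epsilon$, and only the second for
$s=1+\epsilon$.

Maximizers are fixed points of the map that replaces each $z_e$ by the
normalization of $T^{(s)}(z_1,\dots,\,\cdot\,,\dots,z_k)$. On $U_A^k$, this
is the normalization of $A+t_eB$, or of $A^{(s)}+t_1B^{(s)}$ when $e=1$. Here
$t_e$ is a product of $k-1$ bounded ratios, of which at least $k-2$ are at
most $\kappa'$. So the derivative of the map has norm $O(k\kappa'^k)$, with
respect to the maximum of the norms of the $k$ vectors. The same holds on
$U_B^k$. Fix $k$ so that this norm is below $\frac12$.

The location of the maximizers and the bound on the derivative persist,
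uniformly in $s$, for all tensors close enough to
$A^{\otimes k}+B^{\otimes k}$. By Lemma~\ref{lem:limit}, one of these is a
multiple of the signature $T$ of a gadget. Any irrational weights are in the
interior of $\Lambda$, so we may perturb them to be rational.

Each of the convex sets $U_A^k$ and $U_B^k$ now contains at most one
maximizer of $T^{(s)}$. The values of $s$ for which they contain one form two
non-empty closed sets that cover the interval, so these sets meet. The values
of $s$ with two maximizers form a semi-algebraic set defined over the real
algebraic numbers, and it avoids the endpoints. We choose an algebraic point
$s_*$ in it.
\end{proof}

The points $z^0$ and $z^1$ form a finite semi-algebraic set, so their entries
are algebraic too. Put $A_*=z^0_k$ and $B_*=z^1_k$.

\begin{proposition}
\label{prop:gadget}
There is a randomized algorithm with an approximation oracle for
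$\numCSPd(\F,\Lambda)$ that does the following. Given $r\geq 1$, a rational
$\theta>0$ and $\delta\in(0,\frac12)$, it outputs a gadget with $r$ ports and
a number $\alpha$. With probability at least $1-\delta$, each entry of the
signature is within a factor $e^{\pm\delta}$ of the corresponding entry of
\[
  \alpha\bigl(A_*^{\otimes r}+\theta B_*^{\otimes r}\bigr).
\]
The running time is polynomial in the input length and in
$M=2^r(\theta+1/\theta)/\delta$.
\end{proposition}
\begin{proof}
Write $T_*=T^{(s_*)}$, $p^i=z^i_1(w)^2$ and $c_i=\prod_{e<k}z^i_e(0)$. Define
$t_*$ by $t_*c_1^r=\theta(1-t_*)c_0^r$, and note that
$M^{-C}\leq t_*\leq 1-M^{-C}$. Let $N$ be a sufficiently large fixed power of
$\lceil M\rceil$. Choose a random $N$-lift, and suppose that it satisfies
Lemma~\ref{lem:lift} for $T_*$, $z^0$ and $z^1$. For
$|s/s_*-1|\leq N^{-1/4}$, let $\mu_s$ be the Gibbs distribution of the same
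lift of $T^{(s)}$. Relative to $s_*$, each configuration's weight is
multiplied by $(s/s_*)^{2N\hat p_1(w)}$, which is within
$\exp(\pm CN^{3/4})$.

By Lemma~\ref{lem:norm}, $\Phi_{T_*\otimes T_*}$ has exactly four maximizers,
namely the $\pi_{z^i}\otimes\pi_{z^j}$. They are interior points, near which
it is analytic. By \L{}ojasiewicz's inequality \cite{BM} and compactness, its
deficit from the maximum is at least $c$ times a fixed power of the distance
to these four points. Lemma~\ref{lem:lift}(c) now shows that, under each
$\mu_s$,
\begin{equation}
\label{eq:pure}
  \hat\rho\text{ is within }N^{-c}\text{ of some }
  \pi_{z^i}\otimes\pi_{z^j},\text{ except with probability }\exp(-N^{2/3}).
\end{equation}

Let $t(s)$ be the probability that $\hat p_1(w)>(p^0+p^1)/2$. By
Lemma~\ref{lem:lift}(a) and (b), at $s_*$ each of the two phases has
probability at least $\exp(-CN^{2/3})$. At the ends of the range of $s$, the
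field changes the odds by a factor of at least $\exp(cN^{3/4})$. So $t(s)$ is
at most $\exp(-N^{2/3})$ near the lower end and at least $1-\exp(-N^{2/3})$
near the upper end. By \eqref{eq:pure},
\[
  \E_{\mu_s}\hat p_1(w)=p^0+t(s)(p^1-p^0)\pm N^{-c}.
\]
The left-hand side is $CN$-Lipschitz in $s$. We can estimate it to within
$1/N$ by calling the oracle on the lift and on its pinnings at single
variables. Bisect the range, stopping when the estimate is within $2/N$ of
$p^0+t_*(p^1-p^0)$. After $O(\log N)$ steps, this finds a rational $s$ with
$|t(s)-t_*|\leq N^{-c}$.

Now choose $r$ left copies at random and open them at port $k$. Apply
Lemma~\ref{lem:sample}, \eqref{eq:pure} and Chebyshev's inequality to each of
the $q^r$ patterns in \eqref{eq:open}. Since $N$ is a large power of $M$, with
probability at least $1-\delta/2$ the copies are distinct and every numerator
in \eqref{eq:open} is within $N^{-c}$ of
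\[
  (1-t_*)\prod_j\pi_{z^0}(y_j)+t_*\prod_j\pi_{z^1}(y_j).
\]
This quantity is at least $c^r$, so the error is a factor within
$e^{\pm\delta/4}$. The first coordinate of each $y_j$ is 0, so
$T^{(s)}(y_j)/T_*(y_j)$ does not depend on the pattern. Up to this error, the
signature is therefore proportional to
\[
  (1-t_*)c_0^rA_*^{\otimes r}+t_*c_1^rB_*^{\otimes r},
\]
and hence to $A_*^{\otimes r}+\theta B_*^{\otimes r}$. Finally, we obtain
$\alpha$ by estimating one entry of the signature with the oracle.
\end{proof}


\section{Complexity}
\label{sec:Complexity}

Call $\F$ \emph{antiferromagnetic} if fixing all but two arguments of some
member gives a symmetric non-singular matrix with exactly one positive
eigenvalue. Examples are disequality, the antiferromagnetic Potts
interaction, and NAND and OR of any arity at least two.

\begin{proposition}
\label{prop:hard}
If $\numCSPd(\F,\Lambda)$ is not $K_0$-stable, then
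$\numBIS\APred\numCSPd(\F,\Lambda)$. If, in addition, $\F$ is
antiferromagnetic, then there is no FPRAS for $\numCSPd(\F,\Lambda)$ unless
$\NP=\RP$.
\end{proposition}
\begin{proof}
Let $H$ be a graph of maximum degree 6 with $n$ vertices, none of them
isolated, and let $i(H)$ be its number of independent sets. Let
$\epsilon\in(0,1)$ be the required accuracy. For $\beta\in(0,1)$, put
$Z_\beta=\sum_{X\subseteq V(H)}\beta^{e(X)}$, where $e(X)$ is the number of
edges inside $X$. This is the expected number of independent sets after each
edge is deleted independently with probability $\beta$. Deleting an edge at
most doubles that number, so
\[
  i(H)\leq Z_\beta\leq(1+\beta)^{3n}\,i(H).
\]
It therefore suffices to approximate $Z_\beta$ for some
$\beta\leq\epsilon/(12n)$.

Suppose first that $H$ is bipartite. Let $\kappa=\ip{A_*,B_*}\in(0,1)$, and
let $m=O(\log(n/\epsilon))$ be such that $\beta=\kappa^{2m}$ is small enough.
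For each vertex $v$, use Proposition~\ref{prop:gadget} to build a gadget with
$m\deg(v)$ ports and accuracy $\delta=\epsilon/(20n)$. For its parameter
$\theta_v$, take a close rational approximation to $\kappa^{m\deg(v)}$ on the
left side and to $\kappa^{-m\deg(v)}$ on the right. This takes time
polynomial in $n$ and $1/\epsilon$. For each edge of $H$, glue $m$ pairs of
ports.

All signatures are positive, so replacing them by their ideal values changes
the total weight by a factor within $e^{\pm\epsilon/10}$. Expand the ideal
signatures, writing $\sigma_v=0$ for the term in $A_*$ and $\sigma_v=1$ for
the term in $B_*$. Apart from the known factors $\alpha$, an edge from $u$ on
the left to $v$ on the right contributes
\[
  \kappa^{m(|\sigma_u-\sigma_v|+\sigma_u-\sigma_v)}.
\]
This is $\beta$ if $(\sigma_u,\sigma_v)=(1,0)$, and 1 otherwise. Taking $X$
to consist of the left vertices with $\sigma=1$ and the right vertices with
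$\sigma=0$, we see that the sum is $Z_\beta$. One more oracle call and
Theorem~\ref{thm:known} give the first claim.

Now let $\F$ be antiferromagnetic, with matrix $E$, and let $H$ be arbitrary.
Instead of gluing two ports, give each the weight $\lambda_0$ and join them
by the constraint $E$. Put $v_0=\sqrt{\lambda_0}A_*$,
$v_1=\sqrt{\lambda_0}B_*$ and $E_{ij}=v_i^{\mathsf T}Ev_j>0$. The form $E$ is
negative definite on the $E$-orthogonal complement of $v_0$, and $v_1$ is not
a multiple of $v_0$. Hence $E_{00}E_{11}<E_{01}^2$. With
$\theta_v=(E_{00}/E_{01})^{m\deg(v)}$, each edge $uv$ contributes
$E_{00}^m\beta^{\sigma_u\sigma_v}$, where
$\beta=(E_{00}E_{11}/E_{01}^2)^m$. For a suitable $m=O(\log(n/\epsilon))$, we
again obtain $i(H)$, and Theorem~\ref{thm:known} gives the second claim.
\end{proof}

We can now state the dichotomy.

\begin{theorem}
\label{thm:main}
Let $d\geq 2$, let $\F$ be a finite $d$-permissive language over a domain of
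size $q$, and let $\Lambda\subset(0,\infty)^q$ be compact with non-empty
interior.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item If $\numCSPd(\F,\Lambda)$ is $K_0$-stable, then the block dynamics
  mixes in polynomial time on every satisfiable instance, and
  $\numCSPd(\F,\Lambda)$ has an FPRAS.
\item Otherwise, $\numBIS\APred\numCSPd(\F,\Lambda)$. If $\F$ is
  antiferromagnetic, then there is no FPRAS unless $\NP=\RP$.
\end{itemize}
Here $K_0$ is the constant of Lemma~\ref{lem:unstable}.
\end{theorem}
\begin{proof}
The first case follows from Proposition~\ref{prop:mix} and the remarks in
Section~\ref{sec:Prelim}, since repairing $V$ decides satisfiability and
provides a starting state. The second case is Proposition~\ref{prop:hard}.
\end{proof}

In particular, unless \numBIS{} has an FPRAS, such a problem has an FPRAS if,
and only if, the block dynamics mixes in polynomial time. For strictly
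positive languages, for languages satisfying (P2) and for colourings with
$q\geq d+2$, the feasible assignments to a ball are connected by changes of
one variable. In these cases we may replace the block dynamics by Glauber
dynamics.

The first corollary concerns the classes OR-conj and NAND-conj of
\cite{DGJR}. These consist of the relations defined by pins together with,
respectively, ORs or NANDs.

\begin{corollary}
Let $\Gamma$ be a finite subset of OR-conj or of NAND-conj, let $d\geq 2$,
and let $\Lambda\subset(0,\infty)^2$ be compact with non-empty interior. Then
$\numCSPd(\Gamma,\Lambda)$ has an FPRAS, or else it has none unless
$\NP=\RP$.
\end{corollary}
\begin{proof}
We may assume that the relations are non-empty. A variable in a constant
column is forced, so we may also remove these columns. The language then
satisfies (P2), possibly with 0 and 1 exchanged. If every relation is
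complete, the problem is trivial. Otherwise, pinning gives a binary OR or
NAND \cite{DGJR}, so the language is antiferromagnetic. Apply
Theorem~\ref{thm:main}.
\end{proof}

Taking $\Lambda=[1,1+\epsilon]^q$ turns slow mixing for an unweighted problem
into hardness for an arbitrarily small perturbation of it. For colourings,
this gives the following.

\begin{corollary}
Let $d\geq 2$ and $q\geq d+2$, and assume that $\NP\neq\RP$. Suppose that, for
some $\epsilon>0$, there is an FPRAS for the total weight of the proper
$q$-colourings of a graph of maximum degree $d$, where some vertices are
precoloured and each vertex gives each colour a weight in $[1,1+\epsilon]$.
Then Glauber dynamics for $q$-colourings mixes in polynomial time on all
graphs of maximum degree $d$.
\end{corollary}
\begin{proof}
Disequality satisfies (P1) and is antiferromagnetic, and its instances are
the precoloured graphs described. So the second case of
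Theorem~\ref{thm:main} is excluded.
\end{proof}

Several questions remain. The hard case is always witnessed by one finite
probed instance, but we have no bound on its size and no procedure for
deciding stability. We do not know whether the theorem holds when $\Lambda$
is a single point, so that only constants are available. Finally, some
condition like permissiveness is needed for the conclusion about local
chains. Perfect matchings form a problem of degree two on which such chains
need not be irreducible, yet they have an FPRAS \cite{OpenAI}. The
classification of arbitrary relations at degree two, and the complexity of
\numBIS{} itself, are not settled here.


\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ALO} N.~Anari, K.~Liu and S.~Oveis Gharan. Spectral independence in
high-dimensional expanders and applications to the hardcore model. In
\emph{Proc.\ FOCS}, 2020.

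\bibitem{BC} V.~Bapst and A.~Coja-Oghlan. Harnessing the Bethe free energy.
\emph{Random Structures Algorithms}, 49, 2016.

\bibitem{BM} E.~Bierstone and P.~D. Milman. Semianalytic and subanalytic
sets. \emph{Publ.\ Math.\ IH\'ES}, 67, 1988.

\bibitem{BDGJM} A.~Bulatov, M.~Dyer, L.~A. Goldberg, M.~Jerrum and
C.~McQuillan. The expressibility of functions on the Boolean domain, with
applications to counting CSPs. \emph{J.~ACM}, 60, 2013.

\bibitem{CGGGJSV} J.-Y. Cai, A.~Galanis, L.~A. Goldberg, H.~Guo, M.~Jerrum,
D.~\v{S}tefankovi\v{c} and E.~Vigoda. \#BIS-hardness for 2-spin systems on
bipartite bounded degree graphs in the tree non-uniqueness region.
\emph{J.~Comput.\ System Sci.}, 82, 2016.

\bibitem{CCYZ} X.~Chen, Z.~Chen, Y.~Yin and X.~Zhang. Rapid mixing at the
uniqueness threshold. In \emph{Proc.\ STOC}, 2025.

\bibitem{CDGJLMR} X.~Chen, M.~Dyer, L.~A. Goldberg, M.~Jerrum, P.~Lu,
C.~McQuillan and D.~Richerby. The complexity of approximating conservative
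counting CSPs. \emph{J.~Comput.\ System Sci.}, 81, 2015.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for
proving mixing bounds for Markov chains. In \emph{Proc.\ FOCS}, 2022.

\bibitem{DGGJ} M.~Dyer, L.~A. Goldberg, C.~Greenhill and M.~Jerrum. The
relative complexity of approximate counting problems. \emph{Algorithmica},
38, 2004.

\bibitem{DGJR} M.~Dyer, L.~A. Goldberg, M.~Jalsenius and D.~Richerby. The
complexity of approximating bounded-degree Boolean \#CSP. arXiv:0907.2663.

\bibitem{DGJ} M.~Dyer, L.~A. Goldberg and M.~Jerrum. An approximation
trichotomy for Boolean \#CSP. \emph{J.~Comput.\ System Sci.}, 76, 2010.

\bibitem{DSVW} M.~Dyer, A.~Sinclair, E.~Vigoda and D.~Weitz. Mixing in time
and space for lattice spin systems: a combinatorial view. \emph{Random
Structures Algorithms}, 24, 2004.

\bibitem{ES} R.~G. Edwards and A.~D. Sokal. Generalization of the
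Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm.
\emph{Phys.\ Rev.~D}, 38, 1988.

\bibitem{GGY} A.~Galanis, L.~A. Goldberg and K.~Yang. Approximating partition
functions of bounded-degree Boolean counting constraint satisfaction
problems. arXiv:1610.04055.

\bibitem{GSV} A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda.
Inapproximability for antiferromagnetic spin systems in the tree
nonuniqueness region. \emph{J.~ACM}, 62, 2015.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation
algorithms for the Ising model. \emph{SIAM J.~Comput.}, 22, 1993.

\bibitem{JVV} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of
combinatorial structures from a uniform distribution. \emph{Theoret.\
Comput.\ Sci.}, 43, 1986.

\bibitem{LL} J.~Liu and P.~Lu. FPTAS for counting monotone CNF.
arXiv:1311.3728.

\bibitem{LY} J.~Liu and Y.~Yin. Approximating \#BIS in
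$\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In
\emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem{McQ} C.~McQuillan. Degree two approximate Boolean \#CSPs with
variable weights. arXiv:1204.5714.

\bibitem{MWW} E.~Mossel, D.~Weitz and N.~Wormald. On the hardness of sampling
independent sets beyond the tree threshold. \emph{Probab.\ Theory Related
Fields}, 143, 2009.

\bibitem{OpenAI} OpenAI. A fully polynomial randomized approximation scheme
for perfect matchings in general graphs. Preprint, 2026. See also C.~Liu and
B.~Meng, arXiv:2610.26803.

\bibitem{Sly} A.~Sly. Computational transition at the uniqueness threshold.
In \emph{Proc.\ FOCS}, 2010.

\bibitem{SS} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular
graphs. \emph{Ann.\ Probab.}, 42, 2014.

\bibitem{Weitz} D.~Weitz. Counting independent sets up to the tree threshold.
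In \emph{Proc.\ STOC}, 2006.

\bibitem{ZCH} H.~Zhu, L.~Chen and M.~Hayashi. Additivity and non-additivity
of multipartite entanglement measures. \emph{New J.~Phys.}, 12, 2010.

\end{thebibliography}

\end{document}
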